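# Counting sign-changing bubbles and point-vortex equilibria in planar domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bubbling solutions of planar equations with exponential nonlinearity concentrate at equilibria of point vortices of strengths ±1. In domains without symmetry or special shape, equilibria with alternating signs were known only for at most four vortices. We prove that a generic simply connected domain has a nondegenerate equilibrium with $a$ positive and $b$ negative vortices whenever $(a-b)^2\le a+b$, and that this range is sharp. The number of equilibria is at least the number of overpartitions of $\frac12(a+b-(a-b)^2)$. In a generic multiply connected domain every pair $(a,b)$ occurs. We also disprove a conjecture of Grossi and Pistoia, and compute the degree of the two-parameter mean field equation for all noncritical parameters.

## 1. Results

Let $\Omega\subset\mathbb C$ be a smooth bounded domain with $g\ge0$ holes. Write its Dirichlet Green function as $G(z,w)=\Gamma(z-w)+H(z,w)$, where $\Gamma(z)=-\frac1{2\pi}\log|z|$. For nonzero integers $d_1,\dots,d_k$ and distinct points $\xi_i\in\Omega$, the Kirchhoff–Routh function is
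$$\varphi_d(\xi)=\sum_i d_i^2H(\xi_i,\xi_i)+\sum_{i\ne j}d_id_jG(\xi_i,\xi_j).$$
An *equilibrium of type $(a,b)$* is a critical point of $\varphi_d$, where $d$ consists of $a$ entries $+1$ and $b$ entries $-1$. We count equilibria up to relabelling points of the same sign.

Equilibria govern bubbling for the Dirichlet problems
$$-\Delta u=\lambda u|u|^{p-2}e^{|u|^p}\qquad(0<p<2),\tag{1.1}$$
$$-\Delta u=\lambda_+e^u-\lambda_-e^{-u}.\tag{1.2}$$
Zhang [Z, Theorem 1.1] shows that a $C^1$-stable equilibrium, in particular a nondegenerate one, yields solutions $u_\lambda$ of (1.1) for all small $\lambda$. Suitable positive multiples of $-\Delta u_\lambda$ converge to $\sum d_i\delta_{\xi_i}$. Similar reductions are available for the sinh-Poisson equation, which is (1.2) with $\lambda_+=\lambda_-$ [BaP], and for the Lane–Emden equation with large exponent [EMP]. The central question is therefore whether equilibria exist.

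To my knowledge, the best previous results are these.

- Type $(a,0)$ exists if $g\ge1$ (del Pino–Kowalczyk–Musso [DKM]).
- Types with $|a-b|\le1$ exist if $\Omega$ has a symmetry axis (Bartsch–Pistoia–Weth [BPW]).
- In an arbitrary domain, types with $|a-b|\le1$ exist for $a+b\le4$ (Bartolucci–Pistoia [BaP], Bartsch–Pistoia [BP]).
- Kuhl [K] treats arbitrarily many vortices, under conditions that exclude strengths ±1.

The middle two items account for the restrictions in [Z, Theorems 1.2–1.4]. The obstacle is that a cluster with $(a-b)^2=a+b$, such as three positive vortices around a negative one, can collapse at bounded energy.

Let $\mathcal R=\{(i,j)\in\mathbb N_0^2\setminus\{0\}:|i-j|\le1\}$, and define
$$\sum_{a,b\ge0}\mathcal N_g(a,b)x^ay^b=\prod_{(i,j)\in\mathcal R}\frac{1+x^iy^j}{(1-x^iy^j)^g}.$$
Jacobi's triple product identity reads
$$\Theta(x,y):=\prod_{(i,j)\in\mathcal R}(1-x^iy^j)=\sum_{k\in\mathbb Z}(-1)^kx^{k(k+1)/2}y^{k(k-1)/2}.$$
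The overpartition numbers $\bar p(n)=1,2,4,8,14,24,\dots$ are defined by $\sum\bar p(n)q^n=\prod_{n\ge1}\frac{1+q^n}{1-q^n}$, with $\bar p(n)=0$ for $n<0$. They grow like $e^{\pi\sqrt n}/(8n)$. It follows that
$$\mathcal N_0(a,b)=\bar p\Big(\frac{a+b-(a-b)^2}{2}\Big),\qquad \mathcal N_g(a,b)>0\ \text{ for all }a,b\text{ if }g\ge1.$$
We give the set of domains the $C^\infty$ topology.

**Theorem 1.** *Let $a+b\ge1$.*

1. *Among domains with $g$ holes, those having at least $\mathcal N_g(a,b)$ nondegenerate equilibria of type $(a,b)$ form an open dense set.*
2. *If $(a-b)^2>a+b$, no domain sufficiently $C^1$-close to a disc has an equilibrium of type $(a,b)$.*
3. *If $(a-b)^2=a+b>1$, the disc has no equilibrium of type $(a,b)$.*

So the range in the simply connected case is sharp, and genericity cannot be removed from part 1. I do not decide whether every exceptional domain has equilibria of all types with $|a-b|\le1$.

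Theorem 1, Baire's theorem and the quoted result of [Z] give the following. This is our only use of [Z].

**Corollary.** *For a residual set of domains, the following holds for all $p\in(0,2)$ and all $(a,b)\neq(0,0)$ with $\mathcal N_g(a,b)>0$. For small $\lambda$, problem (1.1) has at least $\mathcal N_g(a,b)$ solutions with $a$ positive and $b$ negative isolated bubbles. In particular, it has sign-changing $N$-bubble solutions for every $N\ge2$.*

For solutions of (1.2), put $m^\pm=\lambda_\pm\int e^{\pm u}$. The local masses at a blow-up point have the form $4\pi d(d\pm1)$ with $d\in\mathbb Z\setminus\{0\}$ [JWYZ]. The point is *simple* if $|d|=1$.

**Theorem 2.**

1. *Let $\Omega$ be any domain, $\lambda_+=\lambda$ and $\lambda_-=\lambda^\gamma$. If $\gamma>0$ is irrational and $\mathcal N_g(a,b)>0$, then (1.2) has solutions with $(m^+,m^-)\to8\pi(a,b)$ as $\lambda\to0$. If $\gamma=1$, it has solutions with $m^++m^-\to8\pi N$, for every $N$.*
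2. *For each $N$ there is an open dense set of domains in which every sequence of solutions of (1.2) with $\lambda_\pm\to0$ and $\limsup(m^++m^-)\le8\pi N$ has only simple blow-up points.*

Grossi and Pistoia [GP] constructed non-simple blow-up in centrally symmetric domains, and conjectured that it occurs in every domain. Part 2 disproves this conjecture.

Finally, consider the mean field equation
$$-\Delta u=\rho_+\frac{h_+e^u}{\int h_+e^u}-\rho_-\frac{h_-e^{-u}}{\int h_-e^{-u}}\tag{1.3}$$
with smooth positive weights. On $\Omega$ we impose the Dirichlet condition. On a closed oriented surface $\Sigma$ we subtract the mean of the right side and require $\int u=0$.

**Theorem 3.** *Let $\chi$ be the Euler characteristic of $\Omega$ or $\Sigma$. For $\rho_+\in(8\pi a,8\pi(a+1))$ and $\rho_-\in(8\pi b,8\pi(b+1))$, the Leray–Schauder degree of (1.3) is the coefficient of $x^ay^b$ in*
$$\frac{\Theta(x,y)^\chi}{(1-x)(1-y)}.$$

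The case $a=0$ is due to Chen–Lin [CL], and the case $a=1$ on closed surfaces to Jevnikar–Wei–Yang [JWY]. The analogous problem for the $SU(3)$ Toda system was recently solved in [LLWYZ].

**Method.** We reverse the usual reduction and use the PDE (1.2) to find critical points of $\varphi_d$. Section 3 computes the degree of the solutions with given masses, by localizing with a weight $e^{tf}$ in the spirit of Witten's deformation. (Localization and product formulas are used for Toda systems in [HWZ].) In the disc this degree is usually zero, but the degree among reflection-symmetric functions is $\pm\mathcal N_0(a,b)$. Section 4 interprets the symmetric degree as a Lefschetz number. This gives a bound on homology that survives when the symmetry is destroyed. Section 5 excludes collapse generically, and Section 6 passes from solutions back to equilibria.

## 2. Blow-up analysis

This section is essentially known; see [OS], [JWYZ] and [RT]. We prove the uniform versions that we need, passing to subsequences freely.

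For densities $\mu^\pm$, write $\mu=\mu^+-\mu^-$ and $\nu=\mu^++\mu^-$. Call a sequence of positive $C^1$ densities on a disc $B$ *admissible* if
$$\int_B\nu_n\le C,\qquad\mu_n^+\mu_n^-\le C,\qquad\log\mu_n^\pm=\pm\Gamma*(1_B\mu_n)+\eta_n^\pm,$$
with $\nabla\eta_n^\pm$ locally uniformly bounded. Restrictions to smaller discs are admissible. If $r_n\to0$ and $z_n$ stays in a compact subset of $B$, the *zoom* $\hat\mu_n^\pm(\zeta)=r_n^2\mu_n^\pm(z_n+r_n\zeta)$ is admissible on every disc. An *atom* is a point charged by the weak limit $\nu_\infty$.

**(R)** *If $\nu_n(B')\le2\pi$ on a disc $B'$, then $\mu_n^\pm$ and $\nabla\log\mu_n^\pm$ are locally uniformly bounded in $B'$.*

To see this, restrict to $B'$. The Brezis–Merle inequality [BM] bounds $\exp|\Gamma*(1_{B'}\mu_n)|$ in $L^{3/2}$. The mass bound and Jensen's inequality bound $\eta_n^\pm$ locally from above. So $\nu_n$ is bounded in $L^{3/2}_{\rm loc}$, and (R) follows by bootstrapping.

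Consequently there are finitely many atoms. Away from them, each of $\mu_n^\pm$ converges locally uniformly, either to $0$ or to a positive function.

For a compactly supported vector field $X$, put $k_X(z,w)=(X(z)-X(w))\cdot(z-w)/|z-w|^2$. Integrating $X\cdot\nabla\nu$ by parts and symmetrizing gives
$$\int\nu\operatorname{div}X+\sum_\pm\int\mu^\pm X\cdot\nabla\eta^\pm=\frac1{4\pi}\iint k_X(z,w)\mu(z)\mu(w).\tag{2.1}$$
At an atom $\xi$ with masses $M^\pm$, take $X=(z-\xi)\psi(|z-\xi|/r)$ with $\psi$ a cutoff. The kernel $k_X$ is bounded independently of $r$, and equals $1$ near $(\xi,\xi)$. It is $O(\sqrt r)$ if either point is at distance at least $\sqrt r$ from $\xi$. Letting $n\to\infty$ and then $r\to0$ yields
$$(M^+-M^-)^2=8\pi(M^++M^-).\tag{2.2}$$
In particular $M:=M^++M^-\ge8\pi$.

**Lemma 2.1.** *At each atom, $M^\pm=4\pi d(d\pm1)$ for some $d\in\mathbb Z\setminus\{0\}$. If $d=1$, some zoom $\hat\mu_n^+$ converges locally uniformly to a bubble $8s^2(s^2+|\zeta-\zeta_0|^2)^{-2}$. Moreover, for a fixed $\rho>0$ and every $\epsilon>0$,*
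$$C_\epsilon^{-1}(1+|\zeta|)^{-4-\epsilon}\le\hat\mu_n^+(\zeta)\le C_\epsilon(1+|\zeta|)^{-4+\epsilon}\qquad(|\zeta|\le\rho/r_n).\tag{2.3}$$
*The same holds for $\mu^-$ if $d=-1$.*

*Proof.* We induct on $\lfloor M\rfloor$, over all admissible sequences. Fix a small $\rho$ with $\nu_\infty(\bar B_{3\rho}(\xi))<M+1$. Let $r_n$ be the least radius such that $\nu_n(B_{r_n}(z_n))=M-1$ for some $z_n\in\bar B_\rho(\xi)$. Then $r_n\to0$ and $z_n\to\xi$. The limit of this zoom has total masses $\hat M^\pm\le M^\pm$, with $\hat M^++\hat M^-\ge M-1$. Its atoms $\zeta_j$ have mass at most $M-1$, so by induction they have integer charges $d_j$.

Since $\hat\mu_n^+\hat\mu_n^-\to0$, at most one sign has a nonzero limit density. Suppose this is $e^w$, with sign $+$. Then
$$-\Delta w=e^w+8\pi\sum d_j\delta_{\zeta_j},$$
and integrability forces $d_j<0$. The metric $e^w|d\zeta|^2$ has constant curvature and cone angles in $2\pi\mathbb N$. By Liouville's formula, $e^w=8|F'|^2/(1+|F|^2)^2$ with $F$ meromorphic on $\mathbb C$. Finite area makes $F$ rational, so $\int e^w=8\pi\deg F$. In all cases, therefore, $\hat M^\pm\in8\pi\mathbb N_0$.

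In the zoom at scale $R_nr_n$, with $R_n\to\infty$ slowly, $\hat M^\pm$ are the masses of an atom. Thus they satisfy (2.2), and $\hat M^\pm=4\pi d(d\pm1)$ with $d\ne0$ an integer. By symmetry assume $d>0$.

The annulus $r_n<|z-z_n|<2\rho$ has mass less than $2$. By (R) applied to zooms, $|\nabla\log\mu_n^+|\le C/|z-z_n|$ for $2r_n\le|z-z_n|\le\rho$. In this range the circular mean $\ell(r)$ of $\log\mu_n^+$ satisfies
$$r\ell'(r)=-\frac1{2\pi}\mu_n(B_r(z_n))+O(r)\le-3.\tag{2.4}$$
Hence $\mu_n^+(\{Rr_n<|z-z_n|<\rho\})\le C/R$, and $M^+=\hat M^+$. Now $M^-$ and $\hat M^-$ differ by at most $1$ and solve the same quadratic equation (2.2), whose roots differ by $8\pi(2d+1)$. So $M^-=\hat M^-$.

If $d=1$, the zoom has no atoms and $\deg F=1$, so its limit is a bubble. The slope in (2.4) is within $\epsilon$ of $-4$ for $R_\epsilon r_n\le r\le\rho_\epsilon$. This gives (2.3). ∎

We apply this to the equation
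$$u(z)=\int_UK(z,w)\mu(w)\,dw,\qquad\mu^\pm=\lambda_\pm he^{\pm u},\qquad m^\pm:=\int_U\mu^\pm,\tag{2.5}$$
for $u\in C(\bar U)$, with two kinds of data.

- *Global data.* Here $U=\Omega$ or $\Sigma$, $K$ is the Green function (of mean zero on $\Sigma$), and $h$ is smooth and positive on $\bar U$. On $\Sigma$ we use isothermal charts, in which $K-\Gamma$ is smooth, and absorb the area density into $h$.
- *Local data.* Either $(U,K)$ is as above, or $U\subset\mathbb C$ is bounded and open and $K=\Gamma+H$ with $H$ symmetric and smooth near $\bar U\times\bar U$. An open set $V\Subset U$ is given. The weight $h\ge0$ is bounded, and is smooth and positive near $\bar V$. We consider only solutions with $\nu(U\setminus V)\le1$.

We define $\varphi_d$ using $K$. In the next lemma the data, including $\Omega$, may vary along a convergent sequence.

**Lemma 2.2.** *Consider solutions $u_n$ of (2.5) with $\lambda_\pm$ and $m^\pm$ bounded. There are finitely many atoms $\xi_i$, all in $U$, and $u_n$ is locally bounded on $\bar U\setminus\{\xi_i\}$. Let $d_i$ be the charges of the atoms.*

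1. *If $\lambda_+\to0$, then $\mu_n^+\rightharpoonup\sum4\pi d_i(d_i+1)\delta_{\xi_i}$, so $\lim m^+\in8\pi\mathbb N_0$. The analogous statement holds if $\lambda_-\to0$.*
2. *If both $\lambda_\pm$ are bounded away from $0$, then $u_n$ is uniformly bounded.*
3. *If both $\lambda_\pm\to0$, then*
$$d_i^2\nabla\log h(\xi_i)+4\pi\nabla_{\xi_i}\varphi_d(\xi)=0\quad\text{for all }i.\tag{2.6}$$

*Everything except part 3 also holds with different weights $h_\pm$.*

*Proof.* By the Brezis–Merle inequality, $u_n$ is bounded near any point where $\nu_\infty$ has mass less than $2\pi$. For local data, all atoms thus lie in $\bar V$.

For global data, suppose there is an atom on $\partial\Omega$. Flatten the boundary conformally, so that the atom is the centre $0$ of a half-disc. There $u_n$ is the potential of $\mu_n$ for the kernel $\Gamma(z-w)-\Gamma(z-\bar w)$, plus a harmonic function. The latter has bounded gradient near $0$, by Schwarz reflection. The field $X=z\psi(|z|/r)$ is tangent to the boundary and commutes with conjugation. So (2.1) holds with kernel $k_X(z,w)-k_X(z,\bar w)$, which vanishes near $(0,0)$. The argument for (2.2) now gives $2M=0$, a contradiction.

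Near interior atoms the sequence is admissible, so Lemma 2.1 gives part 1.

In part 2, both limit densities are positive. At an atom with $d>0$, the circular mean of $\log\mu_\infty^+$ is $(4d+o(1))\log(1/r)$. By Jensen's inequality this contradicts integrability. The case $d<0$ is symmetric.

For part 3, write
$$\Psi:=8\pi\sum_jd_jK(\cdot,\xi_j)=-4d_i\log|z-\xi_i|+w_i,\qquad\text{so that}\quad d_i\nabla w_i(\xi_i)=4\pi\nabla_{\xi_i}\varphi_d.\tag{2.7}$$
On a small disc about $\xi_i$ we have $\nabla\eta_n^\pm\to\nabla\log h\pm\nabla w_i$. Now use (2.1) with $X$ constant near $\xi_i$. ∎

We also record the Pohozaev identity. For $X$ constant or $X=z-c$, put
$$\mathcal P_{B,X}(u)=\oint_{\partial B}\Big(\partial_{\mathbf n}u\;X\cdot\nabla u-\tfrac12|\nabla u|^2X\cdot\mathbf n\Big).$$
Solutions of (1.2) satisfy
$$\mathcal P_{B,X}(u)=\operatorname{div}X\int_B\nu-\oint_{\partial B}\nu\,X\cdot\mathbf n.\tag{2.8}$$
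If $w$ is harmonic in $B$ and $z_0\in B$, then
$$\mathcal P_{B,X}\big(Q\Gamma(\cdot-z_0)+w\big)=\frac{Q^2}{8\pi}\operatorname{div}X-Q\,X(z_0)\cdot\nabla w(z_0).\tag{2.9}$$

## 3. Computing degrees

Say that $u$ has *type $(a,b)$* if $|m^+-8\pi a|<1$ and $|m^--8\pi b|<1$. Take global data and small $\lambda_\pm$. By Lemma 2.2, the solutions of type $(a,b)$ form a compact set, whose Leray–Schauder degree is independent of $\lambda_\pm$ and $h$. Let $Z(U)\in\mathbb Z[[x,y]]$ have this degree as its coefficient of $x^ay^b$. Here and below, smallness thresholds may depend on $(a,b)$.

If the data are invariant under $\sigma(z)=\bar z$, define $Z^\sigma(U)$ in the same way in the space of $\sigma$-invariant functions. A domain is *circular* if its boundary components are circles.

**Proposition 3.1.** *For a circular domain or a closed surface, $Z=\Theta^\chi$. For a circular domain with $g$ holes and all centres on the real axis,*
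$$Z^\sigma=\sum_{a,b}(-1)^{a+b}\mathcal N_g(a,b)x^ay^b.$$

*Proof.* **Step 1: local series.** Let $f$ be a smooth function on $\mathbb C$ (or $\Sigma$) with no critical point on $\partial U$. Take local data such that $V$ contains the critical points of $f$ in $U$, and $h=\kappa e^{tf}$ with $\kappa$ fixed.

Multiply (2.6) by $\nabla f(\xi_i)$ and sum over $i$. The logarithmic terms combine into multiples of $k_{\nabla f}(\xi_i,\xi_j)$, which are bounded. Hence
$$t\sum_id_i^2|\nabla f(\xi_i)|^2\le C,\tag{3.1}$$
with $C$ independent of $t$ and of the configuration, once $a+b$ is fixed. For large $t$ all atoms therefore lie in $V$, and $\nu(U\setminus V)\to0$ as $\lambda_\pm\to0$.

So, for $t$ large and then $\lambda_\pm$ small, the degree is defined on the open set of functions of type $(a,b)$ with $\nu(U\setminus V)<1$. Call the generating series $Z(U,f)$. Its constant term is $1$, since solutions of type $(0,0)$ are uniformly small and the right side of (2.5) is then a contraction.

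These estimates are uniform in compact families. Thus $Z(U,f)$ does not depend on $t$, $\kappa$, $V$ or the smooth kernel $H$. It has the following properties.

- *Homotopy.* It is unchanged by deformations of $f$ with no critical point on $\partial U$. It equals $1$ if $f$ has no critical point.
- *Excision.* We have $Z(U,f)=Z(U',f)$ if $U'\Subset U$ contains the critical points. Indeed, for $\kappa=1_{U'}$ the fixed point map factors through restriction to $\bar U'$, and the fixed point index is commutative.
- *Product.* We have $Z(U_1\cup U_2,f)=Z(U_1,f)Z(U_2,f)$ if the closures are disjoint. Indeed, choose $H$ so that $K=0$ between the two pieces. The equation decouples, and the masses on each piece are close to $8\pi\mathbb N_0$. The product formula for the degree applies.

The same properties hold for $Z^\sigma(U,f)$ with symmetric data. If $U_1$ and $\sigma U_1$ have disjoint closures, decoupling also gives
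$$Z^\sigma(U_1\cup\sigma U_1,f)(x,y)=Z(U_1,f)(x^2,y^2).$$

**Step 2: global equals local.** On $\Sigma$, estimate (3.1) holds as it stands, so $Z(\Sigma)=Z(\Sigma,f)$.

Let $\Omega$ be circular. Near each boundary circle $C$, with centre $c$, require $\nabla f=X_C:=\mp(z-c)$, with the sign that points into $\Omega$. In a coordinate making $C$ the unit circle, put
$$H_C(z,w)=\tfrac1{2\pi}\log|1-(z\bar w)^{\pm1}|,$$
with the upper sign for the outer circle. The function $H-\sum_CH_C$ is harmonic in $z$, with boundary values that are smooth uniformly in $w$. It therefore has bounded gradient. Moreover,
$$\sum_{i,j}d_id_jH_C(\xi_i,\xi_j)=-\frac1{2\pi}\sum_{k\ge1}\frac1k\Big|\sum_id_i\xi_i^{\pm k}\Big|^2$$
is nondecreasing along $X_C$, while $\nabla f-X_C$ vanishes near $C$. Hence $\sum_i\nabla f(\xi_i)\cdot\nabla_{\xi_i}\varphi_d$ is bounded below, and (3.1) holds for the global data $h=e^{tf}$. Consequently $Z(\Omega)=Z(\Omega,f)$, and likewise for $Z^\sigma$.

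**Step 3: relations between critical points.** Write $z=s_1+is_2$. Let $Z_{\pm\pm}$ and $Z^\sigma_{\pm\pm}$ be the series of $\pm s_1^2\pm s_2^2$ on a disc. By Step 1, a nondegenerate critical point contributes the series of its quadratic part.

Vary $c$ from $1$ to $-1$ in $s_1^3-cs_1\pm s_2^2$, on a large disc. This gives
$$Z_{+\pm}Z_{-\pm}=1,\qquad Z^\sigma_{+\pm}Z^\sigma_{-\pm}=1.$$
By rotation, $Z_{+-}=Z_{-+}$. So maxima and minima have the same series $\mathsf D$, and saddles have $\mathsf D^{-1}$. Taking $f$ to be Morse in Step 2 gives $Z=\mathsf D^\chi$.

Put $\mathsf A=Z^\sigma_{--}$ and $\mathsf B=Z^\sigma_{++}$. In the family $-s_1^2-s_2^4+cs_2^2$, a maximum splits into a saddle of type $(-,+)$ and two conjugate maxima. Therefore
$$\mathsf A\mathsf B=\mathsf D(x^2,y^2).\tag{3.2}$$

Now take a symmetric Morse function $f$ on a circular domain with real centres. The contribution of each critical point to $Z^\sigma$ can be written as $(\mathsf A\mathsf B)^{\iota/2}(\mathsf A/\mathsf B)^{\iota'/2}$. Here $\iota=\pm1$ is the index of $\nabla f$. The number $\iota'$ is $1$ at a maximum of $f|_{\mathbb R}$, $-1$ at a minimum of $f|_{\mathbb R}$, and $0$ off the axis. We have $\sum\iota=1-g$. Since $\Omega\cap\mathbb R$ consists of $g+1$ intervals, $\sum\iota'=g+1$. Hence
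$$Z^\sigma(\Omega)=\mathsf A\,\mathsf B^{-g}.\tag{3.3}$$

**Step 4: supports.** Take $H=0$, $\kappa=1$ and $f=\pm|z|^2$. Multiplying (2.6) by $\xi_i$ and summing gives
$$\pm t\sum d_i^2|\xi_i|^2=\sum_{i\ne j}d_id_j=(a-b)^2-(a+b)=:\Delta(a,b).$$
Thus $\mathsf A$ is supported in $\{\Delta\le0\}$, $\mathsf B$ in $\{\Delta\ge0\}$, and $\mathsf D$ in both. The set $\{\Delta=0\}$ consists of the points $P_k=\big(\frac{k(k+1)}2,\frac{k(k-1)}2\big)$, $k\in\mathbb Z$. All three series are symmetric in $x$ and $y$, by $u\mapsto-u$.

**Step 5: row sums.** We claim that for each $b$, the coefficients of $x^ay^b$ in $\mathsf D$ sum to zero over $a$, and likewise for $\mathsf A$.

By Step 2, these series are $Z$ and $Z^\sigma$ of the unit disc, where we may take $h=1$. There (2.8) and Cauchy–Schwarz give
$$(m^+-m^-)^2\le8\pi(m^++m^-)-8\pi^2(\lambda_++\lambda_-).$$
So solutions with $m^-\le8\pi b+1$ satisfy $m^+\le C_b$ and $\lambda_+\le C_b$. By Lemma 2.2, for small $\lambda_-$ the degree on $\{|m^--8\pi b|<1\}$ is defined and constant for $\lambda_+\in(0,C_b+1]$. It is zero at $\lambda_+=C_b+1$. For small $\lambda_+$ it is the sum in question.

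**Step 6: solving the relations.** The row containing $P_k$ meets $\{\Delta=0\}$ exactly in $P_k$ and $P_{1-k}$. By Step 5 and symmetry, the coefficient of $\mathsf D$ at $P_k$ is minus its coefficient at $P_{k-1}$. Hence $\mathsf D=\Theta$.

Next put
$$\mathsf A_0=\Theta(x,y)\prod_{n\ge1}\frac{1+(xy)^n}{1-(xy)^n},\qquad\mathsf B_0=\Theta(-x,-y).$$
The product form of $\Theta$ shows that this pair satisfies (3.2). The sum form shows that it satisfies the conclusions of Steps 4 and 5.

Suppose $(\mathsf A,\mathsf B)\ne(\mathsf A_0,\mathsf B_0)$, and take a monomial of least total degree at which they differ. By (3.2), its coefficients in $\mathsf A-\mathsf A_0$ and $\mathsf B-\mathsf B_0$ are opposite, so both are nonzero. By Step 4 its exponent is some $P_k$, and by symmetry we may take $k\ge1$. All other points of $\{\Delta\le0\}$ in that row have smaller total degree. This contradicts Step 5.

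Finally, $\mathsf A_0(-x,-y)=\prod_{\mathcal R}(1+x^iy^j)$ and $\mathsf B_0(-x,-y)=\Theta(x,y)$. So (3.3) completes the proof. ∎

**Proof of Theorem 3.** By Koebe's theorem we may assume that $\Omega$ is circular, since a conformal change only alters the weights. In (2.5), with weights $h_\pm$, replace $\lambda_\pm$ by
$$\Lambda_\pm(u)=\min\Big\{\lambda,\ \rho_\pm\Big/\int h_\pm e^{\pm u}\Big\}.$$
Solutions have $m^\pm\le\rho_\pm$, so they are bounded in $L^1$. Jensen's inequality then gives $\rho_\pm/\int h_\pm e^{\pm u}\le C_0$. For $\lambda>C_0$ the problem therefore has the same solutions and the same degree as (1.3).

Since $\rho_\pm\notin8\pi\mathbb N_0$, Lemma 2.2(1) provides $\lambda_0>0$ such that, for each sign, $\Lambda_\pm\le\lambda_0$ implies $m^\pm<\rho_\pm$, and hence $\Lambda_\pm=\lambda$. For $\lambda\ge\lambda_0$ we thus have $\Lambda_\pm\ge\lambda_0$, and the solutions are uniformly bounded by Lemma 2.2(2). This is uniform along a deformation of the weights, so we may assume $h_+=h_-$.

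Now take $\lambda=\lambda_0$ small. The solutions are exactly those of (2.5) of types $(a',b')$ with $a'\le a$ and $b'\le b$, and the two fixed point maps agree near them. Summing the corresponding coefficients of $\Theta^\chi$ gives the result. ∎

## 4. Removing the symmetry

Take global data on $\Omega$, with $\lambda_+=e^{-L}$ and $\lambda_-=e^{-\gamma L}$ for a fixed $\gamma>0$. Solutions are the critical points on $H_0^1(\Omega)$ of
$$J(u)=\frac12\int|\nabla u|^2-\int h(\lambda_+e^u+\lambda_-e^{-u}).$$
We first show that the energy detects the type, however complicated the blow-up is.

**Lemma 4.1.** *Consider solutions with $L\to\infty$ and $J\le CL$, with data in a compact family. Their masses are bounded, and $J=(m^++\gamma m^-)L+o(L)$.*

*Proof.* Put $E=\int|\nabla u|^2=\int u\mu$ and $S=\int\nu\log^+\nu$. Expressing $\pm u$ through $\log\mu^\pm$ gives
$$E=S+(m^++\gamma m^-)L+O(1+m^++m^-).\tag{4.1}$$
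Since $J=E/2-m^+-m^-$ and $S\ge0$, the masses are bounded. If there are no atoms, then $J\to0$ and $m^\pm\to0$. Otherwise $\ell_n:=\frac12\log\max\nu_n\to\infty$, and by (4.1) it suffices to prove $E=(2+o(1))S$.

Define
$$q(\ell)=\iint_{|z-w|<e^{-\ell}}\mu(z)\mu(w),\qquad v(\ell)=\int_{\{\nu>e^{2\ell}\}}\nu,$$
and define $\tilde q$ like $q$, with $\nu$ in place of $\mu$. The density $\nu$ is bounded near $\partial\Omega$, and $|q(\ell)|\le Ce^{2(\ell_n-\ell)}$. So Fubini's theorem gives
$$E=\frac{\ell_n}{2\pi}\int_0^1q(t\ell_n)\,dt+O(1),\qquad S=2\ell_n\int_0^1v(t\ell_n)\,dt.\tag{4.2}$$

By Helly's theorem, we may assume that the monotone functions $t\mapsto\tilde q(t\ell_n)$ converge pointwise. Let $t\in(0,1)$ be a continuity point of the limit, and put $r_n=e^{-t\ell_n}$. For every $R$, the set $\{r_n/R<|z-w|<Rr_n\}$ has $\nu_n\otimes\nu_n$-measure tending to $0$. Hence every limit of a zoom at scale $r_n$ is either zero or a single point mass.

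Along any subsequence, choose a maximal family of centres $z_n^j$ whose zooms have an atom at $0$ and whose mutual distances are $\gg r_n$. It is finite, because each atom has mass at least $8\pi$. By (R) and maximality, $r_n^2\nu_n\to0$ uniformly outside the discs $B_{r_n/4}(z_n^j)$. The family is nonempty, because $r_n^2\max\nu_n\to\infty$. If $M_j^\pm$ are the masses of these atoms, then
$$q(t\ell_n)\to\sum_j(M_j^+-M_j^-)^2,\qquad v(t\ell_n)\to\sum_j(M_j^++M_j^-).$$
By (2.2), we conclude that $q(t\ell_n)-8\pi v(t\ell_n)\to0$ and $\liminf v(t\ell_n)\ge8\pi$ for almost every $t$. Dominated convergence and Fatou's lemma in (4.2) give $E=2S+o(\ell_n)$ and $\ell_n=O(S)$. ∎

**Proposition 4.2.** *Let $\Omega$ be any domain, and let $\gamma$ be irrational or equal to $1$. Fix $(a,b)$ and put*
$$I=\{(a',b')\in\mathbb N_0^2:a'+\gamma b'=a+\gamma b\},\qquad\mathcal N=\sum_I\mathcal N_g(a',b').$$
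*For large $L$, if all solutions of (1.2) with type in $I$ are nondegenerate, then there are at least $\mathcal N$ of them.*

*Proof.* Map $\Omega$ conformally onto a circular domain $\Omega_1$, which introduces a smooth positive weight. Deform $\Omega_1$ through circular domains $\Omega_s$ to a domain $\Omega_0$ with real centres, and deform the weight to $1$. Pulling back by diffeomorphisms gives a smooth family of functionals $J_s$ on $H_0^1(\Omega_0)$.

Choose $\epsilon>0$ so that no other value $a'+\gamma b'$ lies within $2\epsilon$ of $a+\gamma b$. Put $c_\pm=8\pi(a+\gamma b\pm\epsilon)L$. By Lemmas 2.2 and 4.1, for large $L$ and all $s$, the values $c_\pm$ are regular. The critical points between them are exactly the solutions with type in $I$. Fix such an $L$.

Let $Y_k$ be the sum of the first $k$ Dirichlet eigenspaces of $\Omega_0$. On $Y_k$ we have $J_s\to-\infty$ at infinity, uniformly in $s$. Also
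$$J_s(u)-\tfrac14J_s'(u)u\ge c\|u\|_{H_0^1}^2-C.$$
The maps $u\mapsto e^{\pm u}$ are compact from $H^1_0$ to $L^2$, by the Moser–Trudinger inequality. Hence, as $k\to\infty$, critical points of $J_s|_{Y_k}$ with bounded energy subconverge to critical points of some $J_s$.

For large $k$, then, $c_\pm$ are regular values of every $J_s|_{Y_k}$. The compact pairs
$$(\mathcal W_s,\mathcal W_s^-)=\big(Y_k\cap\{c_-\le J_s\le c_+\},\ Y_k\cap\{J_s=c_-\}\big)$$
are therefore all diffeomorphic.

The involution $\sigma$ acts on the pair at $s=0$. Its Lefschetz number equals the Euler characteristic of the fixed pair. By Poincaré–Hopf, this is the degree of the gradient of $J_0$ on the $\sigma$-invariant part of $\mathcal W_0$. For large $k$, that degree is the Leray–Schauder degree of the symmetric solutions with type in $I$. (The degrees in $H_0^1$ and in $C(\bar\Omega_0)$ agree, by commutativity of the index.) All types in $I$ have the same sum $a'+b'$, so Proposition 3.1 shows that the Lefschetz number is $\pm\mathcal N$. An involution has eigenvalues $\pm1$ on homology, and therefore
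$$\dim H_*(\mathcal W_1,\mathcal W_1^-;\mathbb Q)=\dim H_*(\mathcal W_0,\mathcal W_0^-;\mathbb Q)\ge\mathcal N.$$

Suppose the critical points of $J_1$ between $c_\pm$ are nondegenerate, and hence finite in number. For large $k$, the function $J_1|_{Y_k}$ has exactly one critical point near each of them, which is nondegenerate, and no others in $\mathcal W_1$. The Morse inequalities finish the proof. ∎

In particular, a solution with type in $I$ exists whenever $\mathcal N>0$. Together with Lemma 2.2(1), this proves **Theorem 2(1)**.

## 5. Blow-up is generically simple

From now on $h=1$. Consider solutions of (1.2) with $\lambda_\pm\to0$ and bounded masses. They converge smoothly away from the atoms to the function $\Psi$ in (2.7), and $\partial_zw_i(\xi_i)=0$ by (2.6).

**Lemma 5.1.** *If $|d_i|\ge2$, then also $\partial_z^3w_i(\xi_i)=0$.*

*Proof.* Write (1.2) as $u_{z\bar z}=F(u)$, where $F''=F$. Differentiation verifies the classical higher conservation law of the sinh-Gordon equation:
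$$\partial_{\bar z}\big(u_{zz}^2+\tfrac14u_z^4\big)=\partial_z\big(F'(u)u_z^2\big).$$
So the form $(u_{zz}^2+\frac14u_z^4)\,dz+F'(u)u_z^2\,d\bar z$ integrates to zero over a small circle about $\xi_i$. On that circle $F'(u_n)\to0$. Hence $\Psi_{zz}^2+\frac14\Psi_z^4$ has zero residue at $\xi_i$.

Taking $\xi_i=0$, we have $\Psi_z=-2d_i/z+\alpha_1z+\alpha_2z^2+\cdots$, with $\alpha_2=\frac12\partial_z^3w_i(0)$. The residue is $8d_i(1-d_i^2)\alpha_2$. ∎

Call $\Omega$ *$N$-good* if, whenever $\sum d_i^2\le N$, every critical point of $\varphi_d$ is nondegenerate and satisfies $\partial_z^3w_i(\xi_i)\ne0$ for all $i$. Generic nondegeneracy alone is due to [BMP].

**Lemma 5.2.** *For any $\Omega$ and almost every small complex polynomial $P$ of degree less than $5N$, the domain $(\mathrm{id}+P)(\Omega)$ is $N$-good.*

*Proof.* For small $P$, the map $\Phi=\mathrm{id}+P$ is conformal near $\bar\Omega$. Fix $d$, of length $k\le N$. By conformal invariance of the Green function, the regular parts for the configuration $\Phi(\xi)$ in $\Phi(\Omega)$ satisfy
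$$\tilde w_j(\Phi(z))=w_j(z)+4d_j\log\Big|\frac{\Phi(z)-\Phi(\xi_j)}{z-\xi_j}\Big|.$$
At the point $\Phi(\xi_j)$ this gives
$$\partial\tilde w_j=\frac{\partial w_j+d_j\Phi''/\Phi'}{\Phi'},\qquad\partial^3\tilde w_j=\frac{d_j\Phi^{(4)}}{2(\Phi')^4}+\text{terms not involving }\Phi^{(4)},$$
with the right sides evaluated at $\xi_j$.

By Hermite interpolation, the $4$-jets of $P$ at the points $\xi_j$ can be varied independently. So the map $(\xi,P)\mapsto(\partial\tilde w_j)_j\in\mathbb C^k$ is a submersion. For each $i$, so is the map $(\xi,P)\mapsto((\partial\tilde w_j)_j,\partial^3\tilde w_i)\in\mathbb C^{k+1}$.

By parametric transversality, for almost every $P$ the value $0$ is regular for these maps as functions of $\xi$. For the first map, this is nondegeneracy. The others then have no zeros, since $\xi$ has only $2k$ real coordinates. There are finitely many choices of $d$, so the lemma follows. ∎

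**Proof of Theorem 2(2).** It suffices to show that all domains near an $N$-good domain $\Omega$ have the stated property. Otherwise a diagonal argument gives solutions on domains $\Omega_n\to\Omega$ with $\lambda_\pm\to0$, limiting mass at most $8\pi N$, and an atom of mass at least $32\pi$. By Lemma 2.2, the atoms form a critical point of some $\varphi_d$ on $\Omega$, with $\sum d_i^2\le N$ and some $|d_i|\ge2$. Lemma 5.1, whose proof is local, contradicts $N$-goodness. ∎

## 6. From solutions to equilibria

Fix $\gamma=\sqrt2$.

**Lemma 6.1.** *Let $\xi$ be a nondegenerate equilibrium, with $d_i=\pm1$. Let $u$ and $\tilde u$ be sequences of solutions of (1.2) with the same $L\to\infty$, both with atoms $\xi_i$ and charges $d_i$. Then eventually $u=\tilde u$, and $u$ is nondegenerate.*

*Proof.* Put $\delta=\sqrt{\lambda_+}$, and $\delta_i=\sqrt{\lambda_\pm}$ according as $d_i=\pm1$. Thus $\delta^{\sqrt2}\le\delta_i\le\delta$. Fix small disjoint discs $B_i$ centred at $\xi_i$, and let $\omega_i=\delta_i^2e^{d_iu}1_{B_i}$.

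**Step 1: masses and centres.** First, $d_iu\ge-C$ on $B_i$. Indeed, if $d_i=1$, then $-u\le C+v$ on $B_i$, where $v$ is the Dirichlet potential of $\mu^-$ in $B_i$. Since $\mu^-(B_i)\to0$, the Brezis–Merle inequality bounds $e^v$, and hence $\mu^-$, in $L^2(B_i)$. So $v$ is bounded. It follows that
$$\mu=\sum d_i\omega_i+O(\delta^2)\quad\text{uniformly in }\Omega.$$

Let $r_i$ be the scale in (2.3). Since $\omega_i\asymp\delta_i^2$ near $\partial B_i$, we have $r_i=\delta_i^{1+o(1)}$. Let $m_i$ be the mass of $\omega_i$ and $z_i$ its centre of mass. By (2.3), $\int|z-z_i|^2\omega_i=O(\delta^{3/2})$. Taylor expansion of $G$ gives, in $C^1$ near $\bigcup\partial B_i$,
$$u=\Psi_{m,z}+O(\delta^{3/2}),\qquad\Psi_{m,z}:=\sum d_jm_jG(\cdot,z_j).$$

For each $i$ and each $X\in\{e_1,e_2,z-\xi_i\}$, put
$$\mathcal F_{i,X}(m,z)=\mathcal P_{B_i,X}(\Psi_{m,z})-m_i\operatorname{div}X.$$
By (2.9), $\mathcal F$ vanishes at $m_i=8\pi$, $z=\xi$. At that point the dilation components have differential $2\,dm_i$. When all $m_j=8\pi$, the translation components equal $-32\pi^2\nabla\varphi_d(z)$. So $d\mathcal F(8\pi,\xi)$ is invertible. By (2.8), $\mathcal F(m,z)=O(\delta^{3/2})$, and hence
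$$|m_i-8\pi|+|z_i-\xi_i|=O(\delta^{3/2})=o(r_i).\tag{6.1}$$

**Step 2: scales.** By (2.3) and (6.1), the zoom $\hat\omega_i$ with centre $\xi_i$ and scale $r_i$ subconverges to a centred bubble $8s^2(s^2+|\zeta|^2)^{-2}$. Green's formula and (6.1) give
$$\log\hat\omega_i=2\log(\delta_i/r_i)+\Gamma*\hat\omega_i+d_iw_i(\xi_i)+o(1).$$
The potential of the bubble is $-2\log(s^2+|\zeta|^2)$. So $sr_i/\varepsilon_i\to1$, where $8\varepsilon_i^2=\delta_i^2e^{d_iw_i(\xi_i)}$.

From now on we zoom at $\xi_i$ with scale $\varepsilon_i$, which does not depend on the solution. For both $u$ and $\tilde u$, the zoom converges to $8(1+|\zeta|^2)^{-2}$ and obeys (2.3).

**Step 3: the linear equation.** Suppose the lemma fails. Then either $\phi=(u-\tilde u)/\|u-\tilde u\|_\infty$ is defined along a subsequence, or we may take $\tilde u=u$ and a kernel element $\phi$ with $\|\phi\|_\infty=1$. In both cases
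$$-\Delta\phi=\sum_iW_i\phi+O(\delta^2),\qquad W_i=\int_0^1\omega_i^\tau\tilde\omega_i^{1-\tau}\,d\tau.$$
The zoom $\hat W_i$ has the same limit and bounds as in Step 2. Put $\alpha_i=\int W_i\phi$ and $\beta_i=\int(z-\xi_i)W_i\phi$. In $C^1$ near $\bigcup\partial B_i$,
$$\phi=\sum_j\big(\alpha_jG(\cdot,\xi_j)+\beta_j\cdot\nabla_{\xi_j}G(\cdot,\xi_j)\big)+O(\delta^{3/2}).$$
The sum is the derivative of $\Psi_{m,z}$ at $(8\pi,\xi)$ in the direction $\dot m_j=d_j\alpha_j$, $\dot z_j=d_j\beta_j/8\pi$.

Subtract the identities (2.8) for $u$ and $\tilde u$, or linearize (2.8) in the kernel case. Since $\mathcal P$ is quadratic, we obtain
$$\big(d\mathcal F(8\pi,\xi)+o(1)\big)(\dot m,\dot z)=O(\delta^{3/2}).$$
Thus $\alpha_i,\beta_i=O(\delta^{3/2})$. In particular, $\alpha_i\log\varepsilon_i\to0$ and $\beta_i/\varepsilon_i\to0$.

Put $\phi_i(\zeta)=\phi(\xi_i+\varepsilon_i\zeta)$ and $A_i=\sup(1+|\zeta|)^3|\hat W_i\phi_i|$, which is bounded. A standard estimate for logarithmic potentials gives
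$$\Big|\Gamma*(\hat W_i\phi_i)(\zeta)+\frac{\alpha_i}{2\pi}\log(1+|\zeta|)\Big|\le CA_i(1+|\zeta|)^{-1/2}.$$
Green's formula now yields, uniformly in $\Omega$,
$$|\phi(z)|\le C\sum_iA_i\big(1+|z-\xi_i|/\varepsilon_i\big)^{-1/2}+o(1).\tag{6.2}$$

So $\phi_i$ subconverges to a solution $\phi_\infty$ of $-\Delta\phi_\infty=8(1+|\zeta|^2)^{-2}\phi_\infty$ that vanishes at infinity. The bounded solutions of this equation are spanned by
$$\frac{1-|\zeta|^2}{1+|\zeta|^2},\qquad\frac{\zeta_1}{1+|\zeta|^2},\qquad\frac{\zeta_2}{1+|\zeta|^2};$$
see [BPa]. Decay excludes the first. The relation $\int\zeta\hat W_i\phi_i=\beta_i/\varepsilon_i\to0$ excludes the other two. Hence $\phi_i\to0$ locally uniformly, and $A_i\to0$ by (2.3). Then (6.2) contradicts $\|\phi\|_\infty=1$. ∎

**Proof of Theorem 1(1).** Nondegenerate critical points persist under small changes of the domain, so the set in question is open. By Lemma 5.2, it suffices to show that it contains every $(a+b)$-good domain.

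In such a domain all equilibria of type $(a,b)$ are nondegenerate, and we may assume there are finitely many. By Lemmas 2.2 and 5.1, every sequence of solutions of type $(a,b)$ with $L\to\infty$ has a subsequence whose atoms are simple and form one of these equilibria. By Lemma 6.1, for large $L$ all solutions of type $(a,b)$ are nondegenerate, and there are no more of them than there are equilibria. By Proposition 4.2, there are at least $\mathcal N_g(a,b)$ such solutions. ∎

**Proof of Theorem 1(2) and (3).** Suppose that $z\cdot\mathbf n>0$ on $\partial\Omega$, and let $\xi$ be an equilibrium of type $(a,b)$. The Pohozaev integral of $\Psi$ with $X=z$ over $\partial\Omega$ is the sum of those over small circles about the $\xi_i$. So (2.9) gives
$$\frac12\oint_{\partial\Omega}(z\cdot\mathbf n)(\partial_{\mathbf n}\Psi)^2=16\pi(a+b).$$
Also $\oint\partial_{\mathbf n}\Psi=-8\pi(a-b)$. By Cauchy–Schwarz,
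$$(a-b)^2\le\frac{a+b}{2\pi}\oint_{\partial\Omega}\frac{ds}{z\cdot\mathbf n}.$$
For domains $C^1$-close to a disc centred at $0$, the integral is close to $2\pi$. This proves (2).

In the disc, equality forces $\partial_{\mathbf n}\Psi$ to be constant. By unique continuation $\Psi$ is then radial, so there is only one vortex. This proves (3). ∎

## References

- [BaP] D. Bartolucci, A. Pistoia, *Existence and qualitative properties of concentrating solutions for the sinh-Poisson equation*, IMA J. Appl. Math. 72 (2007).
- [BM] H. Brezis, F. Merle, *Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions*, Comm. PDE 16 (1991).
- [BMP] T. Bartsch, A. M. Micheletti, A. Pistoia, *The Morse property for functions of Kirchhoff–Routh path type*, Discrete Contin. Dyn. Syst. Ser. S 12 (2019).
- [BP] T. Bartsch, A. Pistoia, *Critical points of the N-vortex Hamiltonian in bounded planar domains and steady state solutions of the incompressible Euler equations*, SIAM J. Appl. Math. 75 (2015).
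- [BPa] S. Baraket, F. Pacard, *Construction of singular limits for a semilinear elliptic equation in dimension 2*, Calc. Var. PDE 6 (1998).
- [BPW] T. Bartsch, A. Pistoia, T. Weth, *N-vortex equilibria for ideal fluids in bounded planar domains and new nodal solutions of the sinh-Poisson and the Lane–Emden–Fowler equations*, Comm. Math. Phys. 297 (2010); erratum, 333 (2015).
- [CL] C.-C. Chen, C.-S. Lin, *Topological degree for a mean field equation on Riemann surfaces*, Comm. Pure Appl. Math. 56 (2003).
- [DKM] M. del Pino, M. Kowalczyk, M. Musso, *Singular limits in Liouville-type equations*, Calc. Var. PDE 24 (2005).
- [EMP] P. Esposito, M. Musso, A. Pistoia, *On the existence and profile of nodal solutions for a two-dimensional elliptic problem with large exponent in nonlinearity*, Proc. London Math. Soc. 94 (2007).
- [GP] M. Grossi, A. Pistoia, *Multiple blow-up phenomena for the sinh-Poisson equation*, Arch. Ration. Mech. Anal. 209 (2013); arXiv:1210.5719.
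- [HWZ] Z. Hu, H. Wang, L. Zhang, *Degree formulas for singular Toda systems of Keller–Segel type on Riemann surfaces with boundary*, arXiv:2612.00743.
- [JWY] A. Jevnikar, J. Wei, W. Yang, *On the topological degree of the mean field equation with two parameters*, arXiv:1602.03354.
- [JWYZ] J. Jost, G. Wang, D. Ye, C. Zhou, *The blow up analysis of solutions of the elliptic sinh-Gordon equation*, Calc. Var. PDE 31 (2008).
- [K] C. Kuhl, *Equilibria for the N-vortex-problem in a general bounded domain*, arXiv:1502.06225.
- [LLWYZ] Y. Lee, H. Li, J. Wei, W. Yang, L. Zhang, *The topological degree of the regular SU(3) Toda system*, arXiv:2611.20013.
- [OS] H. Ohtsuka, T. Suzuki, *Mean field equation for the equilibrium turbulence and a related functional inequality*, Adv. Differential Equations 11 (2006).
- [RT] T. Ricciardi, R. Takahashi, *Blow-up behavior for a degenerate elliptic sinh-Poisson equation with variable intensities*, arXiv:1507.01449.
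- [Z] Y. Zhang, *Sign-changing bubbling solutions for an exponential nonlinearity in $\mathbb R^2$*, arXiv preprint, March 2024.
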